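\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On small Lutz twists and the density of contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $2n+1\geq 5$ a generalized Lutz twist can be achieved by a uniformly small perturbation with bounded derivatives. We moreover show that the isotopy class of any contact structure is $C^0$--dense in its homotopy class of hyperplane fields. For overtwisted structures the density holds in the H\"older topology $C^\theta$ when $\theta<n/(n+1)$ and fails when $\theta>n/(n+1)$. The corresponding $C^0$ statements are false in dimension three.
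\end{abstract}

\maketitle

\section{Introduction}

The Lutz twist is the classical way to make a contact structure on a 3--manifold overtwisted. It can be confined to a very thin neighborhood of a transverse knot, but it is never a small perturbation of a tight structure. Indeed, Colin \cite{Colin} proved that on a closed 3--manifold all contact structures sufficiently $C^0$--close to a given one are isotopic to it. In the same spirit, a smooth plane field $\ker\alpha$ that is a $C^0$--limit of positive contact structures must satisfy $\alpha\wedge d\alpha\geq 0$, see \cite{ET}.

In higher dimensions Niederkr\"uger \cite{Niederkrueger} introduced overtwisted families, also called plastikstufes, and closed examples were found in \cite{Presas,NvK}. Etnyre and Pancholi \cite{EP} proposed a generalized Lutz twist. Their theorem says that a contact structure can be changed near a suitable isotropic submanifold $B$, within its almost contact class, so that it contains an overtwisted family modeled on $B$. As their erratum explains, above dimension five the proof rests on the later $h$--principle of Borman, Eliashberg and Murphy \cite{BEM}, which also implies the theorem directly. Conversely, overtwisted families are now known to force overtwistedness \cite{CMP,Huang}. None of these results controls how far the new structure is from the old one. We prove that it can be as close as Gray's theorem allows.

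\begin{theorem}\label{main}
Let $(M,\xi=\ker\alpha)$ be a contact manifold of dimension $2n+1\geq5$. Let $B$ be a closed connected isotropic submanifold of dimension $n-1$ with trivial conformal symplectic normal bundle, $U$ a connected neighborhood of $B$, and $p\in U-B$. Then there are contact structures $\xi_k=\ker\alpha_k$ and balls $D_k$ shrinking to $p$ such that
\begin{enumerate}
\item $\alpha_k=\alpha$ outside $D_k$, and $\xi_k$ is homotopic to $\xi$ through almost contact structures by a homotopy supported in $D_k$;
\item $\xi_k$ is overtwisted, and $(U,\xi_k)$ contains an overtwisted family whose core is $B$ itself;
\item $\alpha_k\to\alpha$ uniformly, with uniformly bounded first derivatives.
\end{enumerate}
\end{theorem}

In particular $\alpha_k\to\alpha$ in $C^\theta$ for every $\theta<1$ and in $W^{1,q}$ for every $q<\infty$. If $\xi$ is tight, convergence in $C^1$ is excluded by Gray's theorem, and on a closed 3--manifold even uniform convergence is excluded by Colin's.

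Behind Theorem~\ref{main} lies a flexibility shared by all contact structures, tight or not.

\begin{theorem}\label{dense}
Let $\xi$ be a contact structure on a manifold of dimension $2n+1\geq5$, and let $\eta$ be joined to $\xi$ by a compactly supported homotopy of hyperplane fields. If $0\leq\theta<(n-1)/n$, then there are compactly supported isotopies, as $C^0$--small as we wish, whose final maps $\phi_k$ satisfy $\phi_k^*\xi\to\eta$ in $C^\theta$.
\end{theorem}

Thus an isotopy class of contact structures is $C^0$--dense in its homotopy class of hyperplane fields, and tightness is neither $C^0$--open nor $C^0$--closed. For overtwisted structures we determine the critical exponent.

\begin{theorem}\label{sharp}
Let $\xi$ be an overtwisted contact structure on a closed connected manifold of dimension $2n+1\geq 5$.
\begin{enumerate}
\item If $\theta<n/(n+1)$, then every hyperplane field homotopic to $\xi$ is a $C^\theta$--limit of contact structures isotopic to $\xi$.
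\item If $\theta>n/(n+1)$, then some hyperplane field homotopic to $\xi$ is not a $C^\theta$--limit of contact structures.
\end{enumerate}
\end{theorem}

Together with \cite{BEM} this turns their existence theorem into an approximation theorem.

\begin{corollary}\label{cor}
Let $\theta<n/(n+1)$. A hyperplane field on a closed manifold of dimension $2n+1\geq5$ is a $C^\theta$--limit of contact structures if and only if it admits the structure of a complex vector bundle.
\end{corollary}

The corollary applies to every codimension one foliation with complex tangent bundle, so it gives a version of the Eliashberg--Thurston approximation theorem with no exceptional cases. Bertelson and Meigniez \cite{BM} deform foliations into contact structures under hypotheses on tautness and holonomy. Gironella and Yu \cite{GY} obstruct $C^1$--approximations that respect leafwise symplectic data; our approximations carry no such data. We do not settle the endpoint $\theta=n/(n+1)$, nor whether tight structures also reach this exponent.

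The basic construction is an adaptation of Nash's spirals \cite{Nash}. For uses of Nash's method with differential forms see \cite{Gromov}, and see \cite{Schikorra} for a recent one under Pfaffian constraints. The optimal exponent also uses the idea of \cite{EP} to build a Lutz tube from a cover branched along a submanifold that has been made contact by Bourgeois's construction \cite{Bourgeois}.

\section{Background and Notation}

In Subsection~\ref{sec:prim} we reduce approximation problems to perturbations in one direction, and in Subsection~\ref{sec:charts} we give a normal form for these. Subsection~\ref{sec:ot} states what we need about overtwisted structures. Throughout, $n\geq2$, and hyperplane fields are smooth and cooriented.

\subsection{Primitive perturbations}\label{sec:prim}
We write $\|\cdot\|_0$, $\|\cdot\|_1$ and $\|\cdot\|_\theta$ for the $C^0$, $C^1$ and H\"older norms. For forms supported in a fixed compact set,
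\begin{equation}\label{interp}
\|E\|_\theta\leq C\,\|E\|_0^{1-\theta}\,\|E\|_1^{\theta}.
\end{equation}
A \emph{primitive perturbation} of a nowhere zero 1--form $\beta$ is a form $\beta+h\,d\tau$, where $\tau$ is a function on an open set $U$ on which $\beta\wedge d\tau\neq0$, and $h$ has compact support in $U$.

\begin{lemma}\label{decomp}
If two 1--forms are joined by a path of nowhere zero forms that is constant outside a compact set $Z$, then they are joined by a finite sequence of primitive perturbations.
\end{lemma}

\begin{proof}
Let $\beta_t$ be the path and fix $t$. Cover $Z$ by finitely many relatively compact charts, on whose closures each coordinate differential is independent of $\beta_t$. A partition of unity writes any form $E$ supported in $Z$ as a sum of a fixed number of terms $h\,d\tau$, where $\tau$ is one of these coordinates and $\|h\|_0\leq C\|E\|_0$. Take $E=\beta_{t''}-\beta_{t'}$ with $t',t''$ near $t$, and add the terms to $\beta_{t'}$ one at a time. The partial sums stay close to $\beta_t$, so each addition is a primitive perturbation. Now use compactness of $[0,1]$.
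\end{proof}

The condition that $\beta\wedge d\tau\neq0$ on $\supp h$ is $C^0$--open in $\beta$. So to show that a class of contact forms is $C^\theta$--dense in a homotopy class, it is enough to show that each primitive perturbation of a member is a $C^\theta$--limit of members.

\subsection{Adapted charts}\label{sec:charts}
Let $\alpha_{std}=dt+\sum_{i=1}^n y_i\,dx_i$. If $\alpha$ is contact and $\alpha\wedge d\tau\neq0$, then each point lies in an \emph{adapted chart}, meaning one in which $x_1=\tau$ and $\alpha=g\,\alpha_{std}$ with $g>0$.

To see this, note that on a level set of $\tau$ the form $\alpha\wedge d\alpha^{n-1}$ is nowhere zero. Its kernel is a line field whose local leaf space inherits a contact structure. Darboux's theorem, with $\tau$ as a parameter, gives functions with $\alpha=g\,(dt+\sum_{i\geq2}y_i\,dx_i)$ on each level set. Then $\alpha=g\,\alpha_{std}$ for some function $y_1$, and the contact condition says that we have coordinates. If $\alpha$ is a $z$--independent form on $N\times\R$ and $\tau=z$, then $g$ and the coordinates other than $x_1$ can be taken independent of $z$.

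In an adapted chart put $s=y_1$ and $\alpha_0=dt+\sum_{i\geq2}y_i\,dx_i$. Any form $\alpha+k\,d\tau$ equals $g\,(\alpha_0+H\,d\tau)$ with $H=s+k/g$, and
\begin{equation}\label{crit}
(\alpha_0+H\,d\tau)\wedge \big(d(\alpha_0+H\,d\tau)\big)^n=\partial_sH\;\alpha_{std}\wedge d\alpha_{std}^n .
\end{equation}
We also use the contact form $dz+\lambda$ on $\C^k\times\R$, where $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$, and we write $w$ for the point of $\C^k$.

\subsection{Overtwisted structures}\label{sec:ot}
An almost contact structure is a hyperplane field with a conformal symplectic structure. We need only the following properties of overtwistedness.

\begin{theorem}[Borman--Eliashberg--Murphy 2015, {\cite[Theorems 1.1 and 1.2]{BEM}}]\label{bem}
Let $A\subset M$ be closed. An almost contact structure that is contact near $A$ is homotopic rel $A$ to a contact structure. If $M-A$ is connected and nonempty, this contact structure may be chosen overtwisted in $M-A$. Moreover, two such overtwisted structures that agree near $A$ and are homotopic rel $A$ as almost contact structures are homotopic rel $A$ through contact structures.
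\end{theorem}

Overtwisted families are defined in \cite[Section 2.3]{EP}. We only need the standard example. Let $\alpha_Y$ be a contact form on a 3--manifold $Y$, and let $\Delta$ be the meridional overtwisted disk of a Lutz tube in $Y$. In $(T^*B\times Y,\lambda_{can}+\alpha_Y)$, the product of the zero section with $\Delta$ is an overtwisted family. Its core is the product of the zero section with the center of $\Delta$.

\section{Twisting contact forms}

In this section we realize a primitive perturbation of a contact form, up to a small error, by pulling back with a diffeomorphism. We begin with the simplest version, which shows the mechanism and is needed for Theorem~\ref{main}.

\begin{lemma}\label{simple}
Let $\alpha+h\,d\tau$ be a primitive perturbation of a contact form $\alpha$, and let $V$ be a vector field with $V\tau=0$. Then $\ker\alpha$ is isotopic, with support near $\supp h$, to the kernel of a form $\alpha+h\,d\tau+E$ for which $E$ and $\mathcal L_VE$ are arbitrarily $C^0$--small.
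\end{lemma}

\begin{proof}
Suppose first that $h=\pm gf^2$, with $f$ compactly supported in an adapted chart. Set
\[
a=\eps f\sin(x_1/\eps^2),\qquad b=\pm2\eps f\cos(x_1/\eps^2),
\]
and let $\phi$ add $a$, $b$ and $-y_2a-\frac12ab$ to $x_2$, $y_2$ and $t$, respectively. This map preserves the level sets of $x_1$ and is $C^1$--close to the identity on each of them. So it is a diffeomorphism isotopic to the identity. Since $\frac12(b\,da-a\,db)=\pm f^2dx_1$, we have
\[
\phi^*\alpha_{std}=\alpha_{std}\pm f^2\,dx_1+b\,dx_2-a\,dy_2 .
\]
Thus $g\,\phi^*\alpha_{std}$ is the required form when $\eps$ is small.

A general $h$ is a finite sum of terms $\pm f^2$ supported in adapted charts, because $4h=(\chi+h)^2-(\chi-h)^2$ whenever $\chi=1$ on $\supp h$. We treat these terms in turn. This is possible since $\phi$ preserves $\tau$ and is $C^0$--small, so it pulls adapted charts back to adapted charts that still contain the remaining supports.
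\end{proof}

This twist uses just one symplectic plane. Using all of them gives a better estimate. From now on $L$ is a large real parameter and
\[
\delta=L^{1-n}.
\]
Constants are independent of $L$.

\begin{proposition}\label{twist}
Let $\alpha+h\,d\tau$ be a primitive perturbation of a contact form $\alpha$, let $U$ be a neighborhood of $\supp h$, and let $\eps>0$. For all large $L$ there is an isotopy, compactly supported in $U$ and moving points less than $\eps$, that pulls $\ker\alpha$ back to the kernel of $\alpha+h\,d\tau+E$. Here $E$ is supported in a fixed compact subset of $U$, and
\[
\|E\|_0\leq C\delta,\qquad \|E\|_1\leq CL .
\]
Suppose instead that the manifold is $N\times\R$, that $\tau=z$, and that $\alpha$, $h$ and $U$ are independent of $z$, with $h$ compactly supported in $N$. Then the same holds, with supports compact in $N$. In addition, $E$ is $\delta$--periodic in $z$ and $|\partial_zE|\leq C$.
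\end{proposition}

Theorem~\ref{dense} follows at once.

\begin{proof}[Proof of Theorem~\ref{dense}]
By \eqref{interp} we have $\|E\|_\theta\leq CL^{n\theta-(n-1)}$, which tends to $0$ when $\theta<(n-1)/n$. Use Lemma~\ref{decomp} to join forms defining $\xi$ and $\eta$ by a fixed finite sequence of primitive perturbations. Apply Proposition~\ref{twist} to each term in turn, starting each time from the contact form obtained in the previous step.
\end{proof}

\subsection{The twist in a single chart}
To keep the twists from different charts apart, we confine each of them to a periodic window in $\tau$.

\begin{lemma}\label{local}
Let $I\subset\R/\Z$ be an open interval, and let $f$ be a function supported in $I$ such that $\mu=(f')^2$ has integral $1$. Let $h$ have compact support in an open set $U\subset\R^{2n+1}$, and let $\eps>0$. For large $L$ there is an isotopy, supported in $U\cap\{x_1/\delta\in I\}$ and moving points less than $\eps$, whose final map satisfies
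\[
\phi^*\alpha_{std}=\alpha_{std}+h\,\mu(x_1/\delta)\,dx_1+E .
\]
Here $|E|\leq C\delta$ and $|\partial_{x_j}E|\leq CL$ for $2\leq j\leq n$, and all other first partial derivatives of $E$ are bounded by $C$. If instead $h$ and $U$ are independent of $x_1$, with $h$ compactly supported in the other variables, the same holds and $E$ is $\delta$--periodic in $x_1$.
\end{lemma}

\begin{proof}
Write $\hat x=x/\delta$. Let $\chi$ be a cutoff function supported in $U$ and equal to $1$ near $\supp h$; in the second case take it independent of $x_1$. Let $v$ be a cutoff function supported in $I$ and equal to $1$ near $\supp f$. Choose $\kappa>0$ so small that $\kappa|v'|<\frac12$ and $v=1$ within distance $3\kappa$ of $\supp f$. Let $A$ be a large constant, to be chosen before $L$.

\smallskip\noindent{\bf Step 1:} We first compose $n$ shears. With the convention $\hat x_0=\hat x_n$, set
\[
a_2=A\delta\chi f(\hat x_1),\qquad a_j=\kappa\delta\chi\, v(\hat x_1)\sin(L\hat x_{j-1})\quad\text{for } j\neq2 .
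\]
Let $S_j$ add $a_j$ to $x_j$ and $-y_ja_j$ to $t$. It slides points along the lines directed by $\partial_{x_j}-y_j\partial_t$. The derivative of $a_j$ along these lines is $O(\delta)$ if $j\neq1$, and at most $\frac12+O(\delta)$ in absolute value if $j=1$. So $S_j$ is a diffeomorphism, isotopic to the identity by scaling $a_j$. Moreover $S_j^*\alpha_{std}=\alpha_{std}-a_j\,dy_j$.

Let $\Psi=S_2\circ S_3\circ\dots\circ S_n\circ S_1$, and put $X=x\circ\Psi$ and $\hat X=X/\delta$. Since $\Psi$ preserves $y$,
\[
\Psi^*\alpha_{std}=\alpha_{std}-\sum(X_j-x_j)\,dy_j .
\]
Near $\supp h$, and where $\hat x_1$ is within $2\kappa$ of $\supp f$, all the cutoff functions equal $1$. There
\begin{equation}\label{shear}
\hat X_2=\hat x_2+Af(\hat X_1),\qquad \hat X_j=\hat x_j+\kappa\sin(L\hat x_{j-1})\quad\text{for } j\neq2 .
\end{equation}

\smallskip\noindent{\bf Step 2:} Regarding \eqref{shear} as a diffeomorphism of $\R^n$, we express $\mu(\hat x_1)\,d\hat x_1$ in terms of the $d\hat X_i$. Define
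\[
e_2=-\frac{f'(\hat X_1)}{A},\qquad e_{j+1}=-\frac{2}{\kappa L}\,e_j\cos(L\hat x_j)\quad\text{for } 2\leq j\leq n .
\]
Then $e_j=O(L^{2-j})$, and in particular $e_{n+1}=O(\delta)$. Let $W'=\mu$, and read the index $n+1$ on a coordinate as $1$. From \eqref{shear} and $2\cos^2\vartheta=1+\cos2\vartheta$ we get
\begin{align*}
\mu(\hat x_1)\,d\hat x_1&=d\big(W(\hat x_1)-W(\hat X_1)\big)+e_2\,d(\hat x_2-\hat X_2),\\
e_j\,d\hat x_j&=e_{j+1}\,d(\hat x_{j+1}-\hat X_{j+1})-d\Big(\frac{e_j\sin 2L\hat x_j}{2L}\Big)+\frac{\sin2L\hat x_j}{2L}\,de_j .
\end{align*}
Adding these identities gives
\begin{equation}\label{cascade}
\mu(\hat x_1)\,d\hat x_1=e_{n+1}\,d\hat x_1+dc+\sum_{i=1}^n b_i\,d\hat X_i ,
\end{equation}
where
\begin{align*}
c&=W(\hat x_1)-W(\hat X_1)-\sum_{j=2}^n\frac{e_j\sin2L\hat x_j}{2L},\\
\sum_i b_i\,d\hat X_i&=-\sum_{j=2}^{n+1}e_j\,d\hat X_j+\sum_{j=2}^n\frac{\sin2L\hat x_j}{2L}\,de_j .
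\end{align*}
Inverting \eqref{shear} recursively shows that $\partial\hat x_k/\partial\hat X_i=O(L^{k-2})$ for $2\leq k\leq n$. Since $e_j$ is $L^{2-j}$ times a fixed function of $\hat X_1,L\hat x_2,\dots,L\hat x_{j-1}$, it follows that $\partial e_j/\partial\hat X_i=O(1)$. Hence
\[
|b|\leq\|f'\|_0/A+O(1/L).
\]
The functions $b_i$, $c$ and $e_j$ depend only on $x$. They vanish unless $\hat x_1$ is within $\kappa$ of $\supp f$.

\smallskip\noindent{\bf Step 3:} Define $\phi$ by adding $hb$ to the $y$--components of $\Psi$ and $\delta hc$ to its $t$--component. The map $\phi\circ\Psi^{-1}$ preserves the level sets of $X$. Near the support of the added terms, \eqref{shear} shows that $x$ is locally constant on these level sets. So on each level set the added terms have derivative $O(|b|+\delta)$, and this is less than $\frac12$ when $A$ and then $L$ are large. Thus $\phi$ is a diffeomorphism, isotopic to $\Psi$ by scaling the added terms. Increasing $A$ and $L$ makes the whole isotopy $\eps$--small.

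By \eqref{cascade},
\begin{align*}
\phi^*\alpha_{std}&=\Psi^*\alpha_{std}+h\sum b_i\,dX_i+d(\delta hc)\\
&=\alpha_{std}+h\mu(\hat x_1)\,dx_1-\sum(X_j-x_j)\,dy_j-he_{n+1}\,dx_1+\delta c\,dh .
\end{align*}
The last three terms make up $E$. Each of their coefficients is $\delta$ times a function of the point and of $\hat x_1,L\hat x_2,\dots,L\hat x_n$ whose $C^1$--norm is bounded independently of $L$. This gives the estimates.
\end{proof}

\subsection{Combining the charts}

\begin{proof}[Proof of Proposition~\ref{twist}]
Write $h=\sum_{j=1}^J h_j$, with $h_j$ supported in an adapted chart inside $U$ whose conformal factor is $g_j$. Choose intervals $I_0,\dots,I_J\subset\R/\Z$ with disjoint closures, and corresponding functions $\mu_0,\dots,\mu_J$ as in Lemma~\ref{local}. For $j\geq1$ apply that lemma in the $j$th chart to $h_j/g_j$ and $I_j$. The resulting diffeomorphisms $\phi_j$ have disjoint supports. So their composition pulls $\ker\alpha$ back to the kernel of
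\[
\alpha'=\alpha+\sum h_j\,\mu_j(\tau/\delta)\,d\tau+\sum g_jE_j .
\]

It remains to replace $\sum h_j\mu_j$ by its mean $h$. Since $\alpha\wedge d\tau\neq0$, a partition of unity gives compactly supported vector fields $Y_\vartheta$, for $\vartheta\in\R/\Z$, that are tangent to the level sets of $\tau$ and satisfy
\[
\alpha(Y_\vartheta)=h-\sum h_j\,\mu_j(\vartheta).
\]
We may arrange that, for $\vartheta\in I_j$ with $j\geq1$, the field $Y_\vartheta$ is a multiple of $\partial_t$ in the $j$th chart near the support of the cutoff function used for $\phi_j$. The mean $\overline Y$ of the $Y_\vartheta$ lies in $\ker\alpha$. Subtracting $\mu_0(\vartheta)\overline Y$, we may therefore also assume that the mean is zero. Then $Y_\vartheta=\partial_\vartheta Z_\vartheta$ for a periodic family $Z_\vartheta$.

Let $D(p)$ be the image of $p$ under the time $\delta$ flow of $Z_{\tau(p)/\delta}$. This is a diffeomorphism that preserves $\tau$ and is joined to the identity by an isotopy of size $O(\delta)$. In coordinates,
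\[
dD=\mathrm{id}+Y_{\tau/\delta}\otimes d\tau+\delta\cdot(\text{a smooth function of $p$, $\tau/\delta$ and $\delta$}).
\]
Hence $D^*\alpha'=\alpha+h\,d\tau+E$, where $E$ is the sum of $\sum D^*(g_jE_j)$ and a form of size $O(\delta)$ with bounded first derivatives. The first derivatives of $D$ are bounded and its second derivatives are $O(1/\delta)$. So $\|E\|_0\leq C\delta$ and $\|E\|_1\leq CL$.

In the $z$--independent case make all choices independent of $z$. Over the support of $E_j$ we then have $\partial_zD=\partial_{x_1}+O(1)\,\partial_t+O(\delta)$. Therefore $|\partial_zE|\leq C(1+\delta L)$, which is bounded because $n\geq2$.
\end{proof}

\section{Small Lutz twists}

We now show that a compactly supported model can be implanted by a small perturbation. Let $Q_r=\{|w|<r,\ |z|<r\}\subset\C^n\times\R$. By a \emph{dilation} we mean a contactomorphism $(w,z)\mapsto(cw,c^2z)$ of $\ker(dz+\lambda)$.

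\begin{lemma}\label{implant}
Let $\zeta$ be a contact structure on $\C^n\times\R$ that is joined to $\ker(dz+\lambda)$ by a compactly supported homotopy of hyperplane fields. For each $0<r<1$ there is a contact form $dz+\lambda+E_r$, with $E_r$ compactly supported in $Q_r$ and
\[
\|E_r\|_0\leq Cr,\qquad\|E_r\|_1\leq C,
\]
whose kernel is isotopic, with support in $Q_r$, to a dilation of $\zeta$. The constant $C$ is independent of $r$.
\end{lemma}

\begin{proof}
After a dilation, the homotopy is supported in $Q_1$. By Theorem~\ref{dense} we can isotope $\zeta$ inside $Q_1$ to be positively transverse to $\partial_z$. It is then defined by a form $dz+\lambda+\sum h_j\,dw_j$, where $w_1,\dots,w_{2n}$ are the real coordinates on $\C^n$. Remove the terms $h_j\,dw_j$ one at a time using Lemma~\ref{simple} with $V=\partial_z$. The lemma applies because our forms stay positive on $\partial_z$. Finally, divide by the coefficient of $dz$. In this way $\zeta$ is isotoped to $\ker(dz+\lambda+\gamma)$, where $\gamma=\sum\gamma_j\,dw_j$ is compactly supported in $Q_1$ and
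\[
|\gamma|+|\partial_z\gamma|\leq r .
\]

Let $\kappa$ be a nonincreasing function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. For $0<\eps\leq1$ set
\[
G=1-(1-\eps)\,\kappa(|w|/r)\,\kappa(|z|/r).
\]
The form $dz+G\lambda$ is contact, since its volume form is $G^{n-1}(G+\frac12|w|\,\partial_{|w|}G)$ times the standard one. It differs from $dz+\lambda$ by $O(r)$, with derivatives bounded independently of $r$ and $\eps$.

On $Q_{r/2}$ this form is $dz+\eps\lambda=\frac14\eps r^2S^*(dz+\lambda)$, where $S(w,z)=(2w/r,\,4z/\eps r^2)$. Consequently
\[
dz+G\lambda+\tfrac14\eps r^2S^*\gamma=dz+G\lambda+\tfrac12\eps r\sum(\gamma_j\circ S)\,dw_j
\]
is a contact form. The $z$--derivative of its last term is at most $2|\partial_z\gamma|/r\leq2$. The other derivatives of that term are at most $\eps\|\gamma\|_1$, which is less than $1$ for small $\eps$. Letting $\eps$ increase to $1$ and applying Gray's theorem gives the isotopy.
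\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $U$ is relatively compact. Theorem~\ref{bem} provides an overtwisted structure $\zeta$ on $\C^n\times\R$ that is homotopic to the standard one through almost contact structures, with compact support. Apply Lemma~\ref{implant} with $r\to0$ in a Darboux chart for $\alpha$ centered at $p$. This gives overtwisted structures $\xi_k$ satisfying (1) and (3).

To find the overtwisted family we adapt the argument in the erratum to \cite{EP}. By \cite{Weinstein}, $B$ has a neighborhood $V\subset U$, disjoint from the balls $D_k$ for large $k$, of the form $\mathcal O\times D^3$ with contact form $\lambda_{can}+\beta_0$. Here $\mathcal O$ is a neighborhood of the zero section of $T^*B$, the form $\beta_0$ is standard on $D^3$, and $B$ is the zero section times the origin.

Let $\beta_1$ be the result of a full Lutz twist along a transverse circle through the origin. There is a homotopy $(\beta_t,\omega_t)$ of almost contact structures from $\beta_0$ to $\beta_1$ that is fixed near the circle and near $\partial D^3$, see \cite[Lemma 4.5.3]{Geiges}. Let $\rho\colon\mathcal O\to[0,1]$ have compact support and equal $1$ near the zero section. Then $(\lambda_{can}+\beta_\rho,\ d\lambda_{can}+\omega_\rho)$ is an almost contact structure on $V$, homotopic to $\xi$ relative to $B$ and $\partial V$. It is contact near $B\times\Delta$, where $\Delta$ is the overtwisted disk centered at the origin.

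By Theorem~\ref{bem} we can make it contact on all of $V$, without changing it near $B\times\Delta$ or $\partial V$. Extend it by $\xi_k$ outside $V$ and call the result $\xi_k'$. Both $\xi_k$ and $\xi_k'$ are overtwisted in the connected set $U-B$. By Theorem~\ref{bem} and Gray's theorem they differ by an isotopy supported in $U-B$. This isotopy carries $B\times\Delta$ to the required family.
\end{proof}

\section{The optimal exponent}

The first part of Theorem~\ref{sharp} comes from the following improvement on Proposition~\ref{twist}, in which the isotopy class is allowed to change.

\begin{proposition}\label{step}
Let $\theta<n/(n+1)$. Every primitive perturbation of a contact form $\alpha$ is a $C^\theta$--limit of contact forms that are homotopic to $\alpha$ as almost contact structures.
\end{proposition}

The idea is to confine the failure of the contact condition to thin tubes and to fill each tube with a Lutz twist. We then use Proposition~\ref{twist} to turn the new hyperplanes back to their old position. Shrinking a tube by a factor $r$ shrinks its $z$--direction by $r^2$, so the bound on $\partial_zE$ in Proposition~\ref{twist} is essential.

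\subsection{Filling a model tube}
Let $R=[0,u_1]\times[\sigma_0,\sigma_1]$, with coordinates $(u,\sigma)$. We call the three sides other than $\{u=0\}$ the \emph{outer sides}. Let
\[
N=\{w\in\C^{n-1}:|w|^2\leq u_1\}\times[\sigma_0,\sigma_1]\times S^1,
\]
with angular coordinate $\varphi$ on $S^1$, and put $u=|w|^2$.

\begin{lemma}\label{model}
Let $K\colon R\to\R$ satisfy $\partial_\sigma K>0$ near the outer sides. Assume that $K(u,\sigma_1)-K(u,\sigma_0)$ is negative at $u=0$ and has a single zero, which is simple. Then there is a 1--form $F$ on $N$ with the following property. For all large $L$ and every positive $c\in\delta\Z$, there is a contact form
\[
dz+\lambda+K\,d\varphi+F+E\qquad\text{on } N\times\R/c\Z .
\]
The forms $F$ and $E$ vanish near the boundary and have no $dz$--component, and
\[
|E|\leq C\delta,\qquad|\nabla_NE|\leq CL,\qquad|\partial_zE|\leq C .
\]
\end{lemma}

\begin{proof}
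Let $\gamma=\lambda/u$, which is the standard contact form on $S^{2n-3}$. Suppose $P=(p_0,p_1,p_2)\colon R\to\R^3-\{0\}$ is such that $p_1/u$ is smooth and positive. Then
\[
\alpha_P=p_0\,dz+p_1\gamma+p_2\,d\varphi
\]
is a smooth form, and $\alpha_P\wedge d\alpha_P^n$ equals $(p_1/u)^{n-2}\det(P,\partial_uP,\partial_\sigma P)$ times a fixed volume form. So $\alpha_P$ is a positive contact form exactly where the radial projection $[P]$ to the hemisphere $S^2_+=\{p_1\geq0\}$ is an orientation preserving immersion. The given form corresponds to $P=(1,u,K)$.

\smallskip\noindent{\bf Step 1:} We insert the Lutz twist. The image of the outer sides under $[P]$ is an arc with one double point. Choose a point $o$ inside its loop; note that $p_0>0$ at $o$. Let $\widetilde S\to S^2_+$ be the double cover branched at $o$, so that $\widetilde S$ is a disk. The loop winds once around $o$, so the arc lifts to a properly embedded arc, which cuts $\widetilde S$ into two disks. The restriction of $[P]$ to a thin collar of the outer sides lifts to an embedding in one of these disks, and this extends to a diffeomorphism from $R$ onto that disk.

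Projecting back and rescaling, we get a map $P'=(p_0,p_1,p_2)$ equal to $P$ near the outer sides. The form $\alpha_{P'}$ is contact, except over at most one branch point $q\in R$.

\smallskip\noindent{\bf Step 2:} We restore transversality to $\partial_z$. Let $\chi$ be a function on $R$ that equals $1$ near $\{p_0\leq0\}$ and vanishes near $q$ and the outer sides. For small $\eps>0$ the form
\[
\alpha_{P'}+\eps\chi\,d\sigma=p_0\,dz+\Lambda
\]
is still contact away from $q$, and $\Lambda\neq0$ wherever $\chi=1$. Choose $h$ supported in the interior of $\{\chi=1\}$ with $p_0+h>0$ on $R$. The second part of Proposition~\ref{twist} gives a form $(p_0+h)\,dz+\Lambda+E$ that is contact away from $q$ and descends to $N\times\R/c\Z$. Divide it by its $dz$--coefficient. The result has the required shape and bounds, with
\[
F=\frac{\Lambda}{p_0+h}-\lambda-K\,d\varphi .
\]

\smallskip\noindent{\bf Step 3:} It remains to make the form contact over $q$. We do this by an arbitrarily $C^\infty$--small change, which can be absorbed into $E$ after normalizing again. Near $q$, up to a positive factor, our form is the pullback of the contact form $\gamma+p_0\,dz+p_2\,d\varphi$ on $S^{2n-3}\times T^2\times D^2$. Here $(p_0,p_2)$ are now coordinates on $D^2$, and the pullback is by the double cover branched along $\Sigma=S^{2n-3}\times T^2\times\{o\}$.

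We claim that $\Sigma$ is a $C^\infty$--limit of contact submanifolds. Pick $(a,a')$ near $o$ with $ac/\pi$ and $a'$ rational. Let $G=G_1+iG_2=\sum w_j^k$, with $k$ chosen so that
\[
\widetilde G(w,z,\varphi)=G\big(e^{2i(az+a'\varphi)}w\big)
\]
is single valued on $S^{2n-3}\times T^2$. The Reeb flow of $\gamma$ is $w\mapsto e^{2it}w$. So the form induced on the graph $(p_0,p_2)=(a,a')+\eps'(\widetilde G_1,\widetilde G_2)$ is locally isomorphic to the form $\gamma+\eps'(G_1\,dz+G_2\,d\varphi)$ of \cite{Bourgeois}. For $\eps'\neq0$, the volume form of the latter is a nonzero constant times
\[
\big[(n-2)\,\gamma\wedge d\gamma^{n-3}\wedge dG_1\wedge dG_2+d\gamma^{n-2}\wedge(G_1\,dG_2-G_2\,dG_1)\big]\wedge dz\wedge d\varphi .
\]
Since $G$ is holomorphic and homogeneous, both terms in the bracket are nonnegative multiples of $\gamma\wedge d\gamma^{n-2}$. The second is positive where $G\neq0$. The first is positive where $G=0$, because $G$ has no critical point away from the origin. (When $n=2$ the first term is absent and $G$ has no zeros on the sphere.) This proves the claim.

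After a $C^\infty$--small isotopy downstairs we may therefore assume that the branch locus is contact. The usual construction \cite[Theorem 7.5.4]{Geiges} now applies. Namely, let $(\varrho,\vartheta)$ be normal polar coordinates upstairs, and add $\eps''\varrho^2d\vartheta$, cut off away from the branch locus. For small $\eps''$ of the appropriate sign the result is contact.
\end{proof}

\subsection{From primitive perturbations to tubes}

\begin{proof}[Proof of Proposition~\ref{step}]
Let $\alpha+h\,d\tau$ be the perturbation, with $\tau$ defined on $U$. Call a form $\beta$ \emph{admissible} if it is a positive contact form along some compact set $Y\subset U$, and off $Y$ it equals $\alpha+k\,d\tau$, with $k=0$ outside a compact subset of $U$. Its \emph{bad set} $Z=\{\beta\wedge d\beta^n\leq0\}$ is compact and disjoint from $Y$.

An admissible form determines a homotopy class of almost contact structures. This class is represented by $(\beta,\,d\beta+\nu\wedge d\tau)$, with $\nu$ supported in $U-Y$. Indeed, positivity is a convex condition on $\nu$, and it can be met because $\alpha\wedge d\alpha^{n-1}\wedge d\tau\neq0$. The class of $\alpha+h\,d\tau$ is that of $\alpha$.

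Cover the bad set of $\alpha+h\,d\tau$ by finitely many open sets, each relatively compact in a box-shaped adapted chart for $\alpha$. By induction on their number, it is enough to prove the following. Suppose $\beta$ is admissible and $Z\subset O\cup O'$, where $O$ is one of these sets and $O'$ is the union of some others. Then $\beta$ is a $C^\theta$--limit of admissible forms in the same class whose bad sets lie in $O'$.

We work in the chart containing $O$ and drop the conformal factor, so that $\beta=\alpha_0+H\,d\tau$ off $Y$. We view the chart as a product of a \emph{fiber}, with contact form $\alpha_0$, and the $(s,\tau)$--plane. The approximation will depend on a parameter $r\to0$.

\smallskip\noindent{\bf Step 1:} We confine the bad set to disjoint cells. Let $\chi\geq0$ be compactly supported in $O-Y$ and equal to $1$ near $Z-O'$. Let $O''$ be an open set, relatively compact in $O'$, that contains $Z-\operatorname{int}\{\chi=1\}$. Choose $d>0$ so that the closed $d$--neighborhood $\mathcal N$ of $\supp\chi$ lies in $O-Y$ and the $d$--neighborhood of $\overline{O''}$ lies in $O'$. By \eqref{crit} there are constants $A,c_0>0$ with
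\[
\partial_sH+A\chi\geq2c_0\qquad\text{on }\mathcal N-O''.
\]

The fiber has dimension at least $3$, so each of its points lies on arbitrarily small closed transverse curves. Hence the projection of $\supp\chi$ to the fiber is covered by finitely many standard neighborhoods $(B^{2n-2}\times\R/c\Z,\ dz+\lambda)$, each of diameter less than $d/2$.

Translations in $w$, corrected by a linear shear in $z$, preserve $dz+\lambda$. Centering at the points of a lattice of mesh comparable to $r$, we get thin tubes $T_j$, each with its own standard coordinates $(w,z)$. On $T_j$ put $u_j=|w|^2/r^2$ and $T_j(a)=\{u_j\leq a\}$. We can arrange that the $T_j(1)$ cover the projection of $\supp\chi$. We can also color the tubes with $m$ colors, $m$ independent of $r$, so that tubes $T_j(6)$ of the same color are disjoint. Let $i(j)$ be the color of $T_j$.

In the plane choose a doubly periodic family of disjoint closed unit disks, also colored with $m$ colors. Stagger them so that, for each color, the concentric open disks of radius $\frac12$ meet every line $\{\tau=\text{const}\}$. Then there are doubly periodic functions $\psi_i$ with $\partial_s\psi_i=1$ outside the half-size disks of color $i$.

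Let $b\geq0$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\ell=\eps r$, where $\eps\leq1$ will be fixed in Step 2, and set
\[
H'=H+A\,\ell\,\chi\sum_jb(u_j)\,\psi_{i(j)}(s/\ell,\tau/\ell).
\]
Then $\|H'-H\|_0=O(r)$, and $\|H'\|_1$ is bounded on $\mathcal N$ independently of $r$ and $\eps$. For fixed $\eps$, the $k$th derivatives of $H'$ are $O(r^{1-k})$.

A \emph{cell} is a set $T_j(6)\times D$, where $D$ is one of our disks of color $i(j)$, scaled by $\ell$. Its \emph{core} is $T_j(2)\times\frac12D$. The cells are pairwise disjoint, and they have diameter less than $d$ when $r$ is small. Outside the cores, on $\mathcal N-O''$, we have
\[
\partial_sH'\geq\partial_sH+A\chi-O(r)\geq c_0 .
\]
Cells meeting $\overline{O''}$ lie in $O'$, and nothing has changed on cells that miss $\supp\chi$. We ignore both kinds and make the form contact on each remaining cell.

\smallskip\noindent{\bf Step 2:} We put the form on a cell into the model shape. Let $(\rho,\varphi)$ be polar coordinates on $D$, and put $\sigma=\rho^2/\ell^2$ and $u=u_j$. Let $X_{H'}$ be the contact vector field on the fiber with $\alpha_0(X_{H'})=H'$. The fields $\partial_s$ and $\partial_\tau-X_{H'}$ span a connection that is tangent to $\ker(\alpha_0+H'd\tau)$ and whose parallel transport is by contactomorphisms of the fiber. Transport along the rays of $D$ defines a fibered embedding $\Gamma$ of $T_j(5)\times D$.

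The map $\Gamma$ moves points by at most $C\eps r$, with $C$ independent of $\eps$. Fix $\eps$ so small that the image of $\Gamma$ lies in the cell and the core lies in $\Gamma(\{u<3\})$. After all coordinates are rescaled by $1/r$, the transport equation has coefficients with bounded derivatives. So the $k$th derivatives of $\Gamma^{\pm1}$ are $O(r^{1-k})$, uniformly over the cells.

By construction,
\[
\Gamma^*(\alpha_0+H'd\tau)=g\,(dz+\lambda+\ell^2\mathcal H\,d\varphi),
\]
where $\mathcal H=0$ at $\sigma=0$, the functions $g^{\pm1}$ are positive and bounded, and $\nabla g=O(1/r)$. Comparing volume forms gives
\[
2\,\partial_\sigma\mathcal H=(\partial_sH'\circ\Gamma)/g .
\]
Thus there are constants $c_1,C_1>0$, independent of $r$ and of the cell, such that
\[
|\partial_\sigma\mathcal H|\leq C_1\ \text{ everywhere},\qquad\partial_\sigma\mathcal H\geq c_1\ \text{ where } u\geq3\text{ or }\sigma\geq\tfrac14 .
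\]
Integrating along rays also shows that $\ell^2\mathcal H\,d\varphi$ is $O(r)$, with bounded first derivatives.

Now let
\[
K=c_1\sigma-(C_1+c_1)\,b_1(u)\,b_2(\sigma).
\]
Here $b_1\geq1$ on $[0,3]$, $b_1'<0$ on $[0,\frac72)$, and $b_1=0$ on $[\frac72,\infty)$. The function $b_2$ rises from $0$ to $1$ within a compact subinterval of $(\frac18,\frac14)$. Then $K\leq\mathcal H$ where $\sigma\geq\frac12$.

Choose cutoff functions $\chi_1(u)$, equal to $1$ near $[0,4]$ and $0$ near $5$, and $\chi_2(\sigma)$, nonincreasing, equal to $1$ on $[0,\frac12]$ and $0$ near $1$. Replace $\mathcal H$ by
\[
(1-\chi_1\chi_2)\,\mathcal H+\chi_1\chi_2\,K .
\]
This function equals $K$ over $R=[0,4]\times[\frac18,\frac14]$. Its $\sigma$--derivative is positive elsewhere, since $\chi_1\chi_2'\,(K-\mathcal H)\geq0$. So the new form is contact except over $R$. The change we made is $O(r)$, with bounded first derivatives.

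\smallskip\noindent{\bf Step 3:} We fill the model. Over $R$ substitute $w=rw'$ and $z=r^2z'$. The form becomes $r^2(dz'+\lambda'+\eps^2K\,d\varphi)$. The function $\eps^2K$ is independent of $r$ and of the cell, and it satisfies the hypotheses of Lemma~\ref{model}. Apply that lemma with $L\in[1/r,2/r]$ chosen so that $\delta$ divides the period $c/r^2$ of $z'$.

In the unscaled coordinates, $r^2F$ is $O(r)$ with bounded first derivatives. Since $E$ has no $dz'$--component, $r^2E$ is $O(r\delta)=O(r^n)$. Its $z$--derivative is $O(1/r)$, and its other first derivatives are $O(L)=O(1/r)$. These bounds survive multiplication by $g$ and transport by $\Gamma$.

The cells are disjoint, so the same bounds hold for the sums over all cells. By \eqref{interp}, the resulting form $\beta'$ satisfies
\[
\|\beta'-\beta\|_\theta=O(r^{1-\theta})+O(r^{\,n-(n+1)\theta}),
\]
which tends to $0$. Adding the filled cells to $Y$ shows that $\beta'$ is admissible, and its bad set lies in $O'$.

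\smallskip\noindent{\bf Step 4:} Finally we correct the almost contact class, which can have changed only if some cell was filled. The structures attached to $\beta$ and $\beta'$ can be chosen to agree outside a compact subset of the chart, and the chart is a ball. So they differ by an element of $\pi_{2n+1}(SO(2n+1)/U(n))$. This group acts by modifications inside any small ball.

The two hyperplane fields are $C^0$--close, so our element comes from $\pi_{2n+1}(SO(2n)/U(n))$. Its inverse is therefore represented by a compactly supported change of the standard almost contact structure on $\C^n\times\R$ that keeps the hyperplanes fixed. By Theorem~\ref{bem} it is represented by a contact structure $\zeta$ to which Lemma~\ref{implant} applies. Implanting $\zeta$ inside a filled cell restores the class, at arbitrarily small cost in $C^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(1) and Corollary~\ref{cor}]
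By Lemma~\ref{decomp} and Proposition~\ref{step}, a hyperplane field homotopic to $\xi$ is a $C^\theta$--limit of contact structures in the almost contact class of $\xi$. By Lemma~\ref{implant} we may take them to be overtwisted. They are then isotopic to $\xi$ by Theorem~\ref{bem} and Gray's theorem.

A hyperplane field with a complex structure is homotopic, on each component, to an overtwisted contact structure. So it is such a limit. Conversely, a hyperplane field that is $C^0$--close to a contact structure is isomorphic to it as a vector bundle.
\end{proof}

\subsection{The obstruction}
The estimate used here is the known continuity of Jacobians in H\"older norms \cite{BN,Zust}. We include its short proof.

\begin{proof}[Proof of Theorem~\ref{sharp}(2)]
We may assume $n/(n+1)<\theta<1$. For 1--forms supported in a fixed ball in $\R^{2n+1}$, let
\[
J(\gamma_0,\dots,\gamma_n)=\int\gamma_0\wedge d\gamma_1\wedge\dots\wedge d\gamma_n .
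\]
This is symmetric by Stokes' theorem. Let $\gamma^t$ be the mollification of $\gamma$ at scale $t$, so that $|\partial_t\gamma^t|+|d\gamma^t|\leq Ct^{\theta-1}\|\gamma\|_\theta$. By symmetry,
\[
\big|\partial_tJ(\gamma_0^t,\dots,\gamma_n^t)\big|\leq C\,t^{(n+1)(\theta-1)}\prod\|\gamma_i\|_\theta .
\]
The exponent is greater than $-1$, so integrating over $0<t\leq1$ gives $|J|\leq C\prod\|\gamma_i\|_\theta$.

Now suppose $\alpha_k\to\beta$ in $C^\theta$, and let $f$ be a function supported in a chart. Applying the estimate to $f\alpha_k$ and $f\beta$ gives
\[
\int f^{n+1}\alpha_k\wedge d\alpha_k^n\longrightarrow\int f^{n+1}\beta\wedge d\beta^n .
\]
If the $\alpha_k$ are contact, then a subsequence of them induces a single orientation, and $\beta\wedge d\beta^n\geq0$ for that orientation. But by \eqref{crit}, a contact form for $\xi$ has a primitive perturbation $\beta$ for which $\beta\wedge d\beta^n$ takes both signs. Its kernel is homotopic to $\xi$ and is not a $C^\theta$--limit of contact structures.
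\end{proof}

\section{Further Discussion}

We close with a comparison with dimension three and with the two ranges of exponents that remain open.

\subsection{The role of the dimension}
The twist in Lemma~\ref{simple} needs a symplectic plane inside $\xi\cap\ker d\tau$. In dimension three this intersection is only a line, and that is why none of our constructions applies there.

The difference shows clearly on circle bundles. By Corollary~\ref{cor}, every principal circle bundle over a closed almost complex manifold of real dimension at least $4$ carries a contact structure transverse to the fibers, whatever its Euler class. The trivial bundle over $S^2$ carries none \cite{ET}.

\subsection{The remaining exponents}
The proof of Proposition~\ref{step} inserts a Lutz twist in every cell, so it gives no information about a tight isotopy class. For such a class we have density when $\theta<(n-1)/n$. The proof of Theorem~\ref{sharp}(2), which did not use overtwistedness, rules out density when $\theta>n/(n+1)$.

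\begin{quest}
Is the isotopy class of a tight contact structure $C^\theta$--dense in its homotopy class when $(n-1)/n\leq\theta<n/(n+1)$?
\end{quest}

A negative answer would give a way to detect overtwistedness through the H\"older topology.

\begin{quest}
Does Theorem~\ref{sharp}(1) hold at $\theta=n/(n+1)$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{BM} M.~Bertelson and G.~Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, arXiv:2107.08839.

\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem{Bourgeois} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. 2002, no.~30, 1571--1574.

\bibitem{BN} H.~Brezis and H.-M.~Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011), 17--54.

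\bibitem{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019), 563--604.

\bibitem{Colin} V.~Colin, \emph{Stabilit\'e topologique des structures de contact en dimension 3}, Duke Math. J. 99 (1999), 329--351.

\bibitem{ET} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem{EP} J.~B.~Etnyre and D.~M.~Pancholi, \emph{On generalizing Lutz twists}, J. London Math. Soc. 84 (2011), 670--688; with erratum, arXiv:0903.0295.

\bibitem{Geiges} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{GY} F.~Gironella and S.~Yu, \emph{On some rigidity results for high-dimensional confoliations}, arXiv:2610.13927.

\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Huang} Y.~Huang, \emph{On plastikstufe, bordered Legendrian open book and overtwisted contact structures}, J. Topol. 10 (2017), 720--743.

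\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{Niederkrueger} K.~Niederkr\"uger, \emph{The plastikstufe: a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. 6 (2006), 2473--2508.

\bibitem{NvK} K.~Niederkr\"uger and O.~van Koert, \emph{Every contact manifold can be given a non-fillable contact structure}, Int. Math. Res. Not. 2007; arXiv:math/0702228.

\bibitem{Presas} F.~Presas, \emph{A class of non-fillable contact structures}, Geom. Topol. 11 (2007), 2203--2225.

\bibitem{Schikorra} A.~Schikorra, \emph{H\"older maps under Pfaffian constraints}, arXiv:2607.03667.

\bibitem{Weinstein} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.

\bibitem{Zust} R.~Z\"ust, \emph{Integration of H\"older forms and currents in snowflake spaces}, Calc. Var. Partial Differential Equations 40 (2011), 99--124.

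\end{thebibliography}

\end{document}
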